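\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{lem}[thm]{LEMMA}
\newtheorem{cor}[thm]{COROLLARY}

\def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}} \def\R{{\mathbb R}} \def\C{{\mathbb C}}
\def\scrg{{\mathcal G}} \def\scru{{\mathcal U}} \def\scry{{\mathcal Y}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\per}{per}

\begin{document}

\title{Foliating open manifolds by circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every connected noncompact manifold of dimension at least four carries a
$C^\infty$ flow, without fixed points, in which every orbit is periodic.
The bound on the dimension is sharp: a connected noncompact orientable
$3$-manifold with such a flow satisfies $b_1\le1+b_2$.
\end{abstract}

\maketitle

\section{Introduction}

D.~B.~A.~Epstein asked whether $\R^3$ can be foliated by circles, and
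E.~Vogt \cite{V89} proved that it can. Behind that question stands a general
existence problem: Can every open manifold of dimension at least three be
foliated by circles? Here ``open'' means connected, noncompact and without
boundary. The tangent bundle gives no obstruction, since an open manifold has
a nowhere zero vector field. The known obstructions to circle actions do not
apply either, since the lengths of the leaves need not be locally bounded.

We settle this problem, for $C^\infty$ foliations, in every dimension.
Theorem~\ref{thm-yes} says that every open manifold of dimension at least four
has a nowhere zero $C^\infty$ vector field whose orbits are all periodic.
Theorem~\ref{thm-no} says that an orientable open $3$-manifold with such a
vector field has Betti numbers satisfying $b_1\le1+b_2$. It follows that the
open handlebody of genus two has no $C^\infty$ foliation by circles.

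On a compact $3$-manifold, a foliation by circles is a Seifert fibration
\cite{E72}. In higher dimensions, \cite{S76} and \cite{EV78} give particular
compact manifolds foliated by circles of unbounded length. For open manifolds,
the closest earlier work is Vogt's. He constructed foliations by circles on
$\R^3$ and on various other open $3$-manifolds (\cite{V89}, \cite{V94}), and
foliations with compact leaves on higher dimensional Euclidean spaces
(\cite{V93}). To our knowledge, the general problem had not been decided in
any dimension $n\ge3$.

Our plan comes from S.~Adams' counterexample \cite{A15} to Olver's freeness
conjecture. Adams changes a vector field outside a compact set so as to gain
an orbit that is periodic to all orders. He restores the hypothesis needed to
repeat the step, and passes to a limit. In this way he closes up a countable
dense family of orbits in $\R^4$. Each of our steps gains an entire round
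handle of periodic orbits, joined to the earlier ones along a hypersurface on
which the return map is the identity to all orders. The step also creates some
unwanted topology, which later steps push off to infinity.

Other borrowed ideas are Gromov's convex integration \cite{G86}, the reduction
of tangencies to folds as in \cite{EM09}, the cancelling twists of Wilson's
plug \cite{W66}, and Asimov's round handles \cite{As75}. The argument in
dimension three builds on ideas of Epstein \cite{E72}, Weaver \cite{W72} and
Schwartzman \cite{Sc57}. We prove the versions that we need.

We do not treat real analytic foliations, and we do not classify the open
$3$-manifolds that can be foliated by circles.

\section{Notation and terminology}\label{sect-notation}

Manifolds, vector fields and diffeomorphisms are $C^\infty$. Only compact
manifolds may have boundary, and corners are rounded without comment.
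Homology has coefficients in $\Q$, and $b_i$ denotes the dimension of $H_i$.

A vector field is {\bf circular} if it is nowhere zero and each of its maximal
integral curves is periodic. We write $X\sim X'$ if $X'$ is the product of $X$
with a positive function. If $X\sim X'$ and $X$ is circular, then so is $X'$.
A continuous complex valued function {\bf has an argument} if it equals
$re^{i\phi}$, with $r>0$ and with $\phi$ real and continuous.

In \S\ref{sect-corr} and \S\ref{sect-folds}, we fix an integer $n\ge3$ and a
closed connected $(n-2)$-manifold $L$. Let $W:=L\times\R^2$, with points
$(\ell,s,x)$. Define $\pi_0:W\to\C$ by $\pi_0(\ell,s,x)=s+ix$, and let
$$P:=\{x=0\},\qquad\qquad H(c):=\{s\ge c,\ |x|\le1\}.$$
Let $\scrg$ be the group of those diffeomorphisms of $W$ that, for some $c>0$,
are the identity outside $\{s\ge-c,\ |x|\le c\}$.

Let $N$ be a compact $n$-manifold. A {\bf round $k$-handle} on $N$ is a copy of
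$S^1\times D^k\times D^{n-1-k}$, attached by an embedding of
$S^1\times S^{k-1}\times D^{n-1-k}$ in $\partial N$. The coordinate on $S^1$
is $\theta$. To add a {\bf trivial $j$-handle} to $N$ is to form a boundary
connected sum with $S^j\times D^{n-j}$.

Let $M$ be an open manifold. A {\bf core} in $M$ is a nonempty compact
connected submanifold $N$ of codimension zero such that no component of
$M\backslash N$ has compact closure.

\section{Miscellaneous results}

\begin{lem}\label{lem-slow}
Let $\mu:\R\to(0,\infty)$ be continuous. Then there is a $C^\infty$ function
$\eps:\R\to(0,\infty)$, constant on $[j-\frac14,j+\frac14]$ for each $j\in\Z$,
such that $|\eps^{(i)}(s)|\le\mu(s)$ whenever $0\le i\le|s|+2$.
\end{lem}

\begin{proof}
Take a locally finite partition of unity $\{\psi_j\}$ by compactly supported
functions that are constant on each of those intervals. Let
$\eps:=\sum\eps_j\psi_j$. It suffices to impose finitely many upper bounds on
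each constant $\eps_j>0$.
\end{proof}

The next two lemmas are standard. The first is the uniqueness of collars;
see \cite{H76}. For the second, see Chapter~6 of \cite{En89}.

\begin{lem}\label{lem-collar}
Let $S$ be a properly embedded two-sided hypersurface in a manifold $V$. Let
$F$ be a diffeomorphism between neighborhoods of $S$ that fixes $S$ pointwise
and preserves its sides. Let $S_0$ be the set of points of $S$ at which the
germ of $F$ is not the identity. Then $F$ agrees near $S$ with a diffeomorphism
of $V$ that is isotopic to the identity, by an isotopy supported in any
prescribed neighborhood of $S_0$.
\end{lem}

\begin{lem}\label{lem-pointset}
Both of the following hold.
\begin{itemize}
\item[(i)] A compact connected Hausdorff space has no partition into countably
many, and at least two, nonempty closed sets.
\item[(ii)] A compact component of a locally compact Hausdorff space has a
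basis of compact open neighborhoods.
\end{itemize}
\end{lem}

\section{Results about corrugation\label{sect-corr}}

We show here that a nowhere zero vector field on $W$ can be moved, by a
diffeomorphism, so that it is nowhere tangent to the fibers of $\pi_0$.

Say that vector fields $X$ and $X'$ differ by an {\bf elementary change} in a
chart $B$ if $X=X'$ outside a compact subset of $B$, and one of the coordinates
$u$ of the chart satisfies $Xu>0$ and $X'u>0$ on $B$.

\begin{lem}\label{lem-elem}
Let $X,X'$ differ by an elementary change in $B$. Let $\pi:W\to\C$ be a
submersion such that $d\pi(X)$ has an argument. Then there is a diffeomorphism
$h$, compactly supported in $B$ and arbitrarily $C^0$ close to the identity,
such that $d(\pi\circ h)(X')$ has an argument.
\end{lem}

\begin{proof}
Regard $B$ as an open subset of $\R^n$, and rescale so that $Xu=X'u=1$ on $B$.
Let $a:=d\pi(X)$ and $\kappa:=d\pi(X')/a$. Then $\kappa=1$ outside a compact
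subset of $B$, so $T:=\kappa^{-1}((-\infty,0])$ is compact.

At a point of $T$, the vector $X'-\kappa X$ lies in $\ker d\pi$ and not in
$\ker du$, so $d\pi$ maps $\ker du$ onto $\C$. Hence, for $p$ in a neighborhood
$O$ of $T$, there are real linear right inverses $\sigma_p:\C\to\ker du$ of
$d\pi_p$, depending smoothly on $p$.

Choose a smooth $\lambda:B\to[0,1]$, compactly supported in $O$, that is
positive on a compact neighborhood $T_1$ of $T$. Choose a smooth
$\psi:B\to\R$ that is the principal argument of $\kappa$ outside $T_1$. Let
$J:=\int_0^1e^{i\lambda\cos2\pi t}\,dt$. Then $0<J\le1$, with $J=1$ exactly
where $\lambda=0$. Fix a constant $R$ such that $R>|\kappa|$ on $B$ and
$R(1-J)>|\kappa|$ on $T_1$. Then
$$|\kappa-RJe^{i\psi}|<R\qquad\hbox{on }B.$$
On $T_1$ this is the triangle inequality. Off $T_1$, the left side is the
distance between the numbers $|\kappa|\in(0,R)$ and $RJ\in(0,R]$. Define
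$$c(p,t):=Re^{i\psi(p)}\left(e^{i\lambda(p)\cos2\pi t}-J(p)\right).$$
This is $1$-periodic in $t$, has mean zero, and vanishes where $\lambda=0$.
By the inequality above, $\kappa+c$ has an argument within $\pi/2$ of
$\psi+\lambda\cos2\pi t$. That argument is zero for $p$ outside a compact
subset of $B$.

For large $\nu$, let
$$h(p):=p+\frac1\nu\int_0^{\nu u(p)}\sigma_p\big(a(p)c(p,t)\big)\,dt.$$
Then $h$ preserves each hyperplane $u=\hbox{const}$, and on each of them it is
$C^1$ close to the identity. So $h$ is a diffeomorphism. We have
$$d(\pi\circ h)(X')(p)=a(p)\,\big[\kappa(p)+c(p,\nu u(p))+O(1/\nu)\big],$$
where the error is uniform and is supported in the support of $\lambda$.
For large $\nu$, the right side has an argument on $W$.
\end{proof}

\begin{lem}\label{lem-arg}
Let $X$ be a nowhere zero vector field on $W$. Then there exists $g\in\scrg$
such that $d\pi_0(g_*X)$ has an argument on $H(-1)$.
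\end{lem}

\begin{proof}
Since $W$ is homotopy equivalent to an $(n-2)$-complex, and $S^{n-1}$ is
$(n-2)$-connected, there is a smooth homotopy $X_t$ of nowhere zero vector
fields from $\partial_s$ to $X$.

We break this homotopy into elementary changes. Take a locally finite partition
of unity $\{\rho_j\}$ with compact supports, and consider the fields
$p\mapsto X_{t(p)}(p)$, as the function $t$ increases from
$\rho_1+\cdots+\rho_{j-1}$ to $\rho_1+\cdots+\rho_j$. Divide this path into
finitely many compactly supported steps, each turning the field by less than
$\pi/4$. By linear interpolation and a finite partition of unity, each step is
a finite succession of elementary changes in small charts. We get fields
$X^0=\partial_s,X^1,X^2,\ldots$, eventually equal to $X$ on each compact set,
such that $X^{i-1}$ and $X^i$ differ by an elementary change in a chart $B_i$.
The $B_i$ form a locally finite family, and we may assume that each
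$\pi_0(B_i)$ has diameter at most $1$.

By Lemma~\ref{lem-elem} and induction, choose $h_i$ supported in $B_i$ such
that $|\pi_0\circ h_i-\pi_0|<2^{-i}$ and such that
$d(\pi_0\circ h_1\circ\cdots\circ h_i)(X^i)$ has an argument. By local
finiteness and the bound on displacements, the maps $h_1\circ\cdots\circ h_i$
and their inverses stabilize on each compact set. So their limit $g_\infty$ is
a diffeomorphism. The function $d(\pi_0\circ g_\infty)(X)$ is nowhere zero and
has winding number zero on every loop, so it has an argument.

Define $g$ in the same way as $g_\infty$, but using only those $h_i$ for which
$B_i$ meets $\{s\ge-3,\ |x|\le3\}$. Then $g\in\scrg$. Also, $g=g_\infty$ on
the open set $\{s>-2,\ |x|<2\}$, which contains $g^{-1}(H(-1))$.
\end{proof}

\section{The ``scroll'' curves $\Gamma$ in $\C$}

We will use a sine wave that has been wound up into a double spiral, or scroll,
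at each inflection point. As one travels from the center of one scroll to the
center of the next, the tangent turns steadily in one direction, through a
range of angles that we are free to prescribe.

\begin{lem}\label{lem-scroll}
To each sequence $T_1,T_2,\ldots$ in $[2,\infty)$, one can associate a
diffeomorphism $\Theta$ of $\C$ with the following properties.
\begin{itemize}
\item[(i)] $\Theta$ is supported in the unit discs about $\pi,2\pi,\ldots$.
On the $k$th disc it depends only on $T_k$, and it does so smoothly.
\item[(ii)] Let $\Gamma(a):=\Theta(a+i\sin a)$. Let $\alpha$ be the continuous
argument of $\Gamma'$ with $\alpha(0)=\pi/4$. Then $\alpha(k\pi)=(-1)^kT_k$,
for all $k\ge1$.
\item[(iii)] Let $k\ge1$ and $a\in[k\pi,(k+1)\pi]$. If $\alpha(a)$ differs from
both $\alpha(k\pi)$ and $\alpha((k+1)\pi)$, then $(-1)^k\alpha'(a)<0$.
\end{itemize}
\end{lem}

\begin{proof}
Near $0$, the sine curve consists of two arms $\pm re^{i\tau_0}$, where
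$\tau_0=\pi/4-r^2/24+O(r^4)$ is a smooth even function of $r$. Let
$\rho:=-\log r$, and use dots for derivatives in $\rho$. Fix $\rho_0>0$ such
that $\dot\tau_0>0$ and $\ddot\tau_0<0$ for $\rho\ge\rho_0$. Choose a smooth,
concave, unbounded function $G$ on $[\rho_0,\infty)$, with $\dot G>0$, that
equals $\tau_0$ on $[\rho_0,\rho_0+1]$. Choose a smooth concave function $\eta$
with $\eta(y)=y$ for $y\le-1$, with $\eta'(y)>0$ for $y<1$, and with
$\eta(y)=0$ for $y\ge1$. For $T\ge2$, let
$$\tau_T:=T+\eta(G-T).$$
Then $\tau_T$ is concave and nondecreasing in $\rho$. It equals $\tau_0$ on
$[\rho_0,\rho_0+1]$, and it equals $T$ for large $\rho$.

Let $\Theta$ rotate the circle of radius $r\le e^{-\rho_0}$ about $k\pi$
through the angle $(-1)^k(\tau_{T_k}-\tau_0)$, and let $\Theta$ be the identity
elsewhere. Then (i) holds. On both arms of the $k$th scroll, with
$\tau:=\tau_{T_k}$, we have
$$(-1)^k\alpha=\tau-\arctan\dot\tau,\qquad\qquad
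(-1)^k\dot\alpha=\dot\tau-\frac{\ddot\tau}{1+\dot\tau^2}\ge\dot\tau.$$
Wherever $\dot\tau=0$, we have $(-1)^k\alpha=T_k$. Between the scrolls,
$\Gamma$ is an arc of the sine curve with no inflection point. This gives (ii)
and (iii).
\end{proof}

\section{Results about folds\label{sect-folds}}

Let $c>0$. A vector field $X$ on $W$ is {\bf folded beyond $c$} if both of the
following hold.
\begin{itemize}
\item The zero set of the function $Xx$ on $P\cap\{s\ge c\}$ is the union of
the graphs $s=s_j(\ell)$ of smooth functions $c<s_1<s_2<\cdots$ tending
uniformly to infinity.
\item $X(Xx)\ne0$ on each of these graphs.
\end{itemize}

\begin{lem}\label{lem-folded}
Assume that $d\pi_0(X)$ has an argument on $H(-1)$. Then there exist
$g\in\scrg$ and $c>0$ such that $g_*X$ is folded beyond $c$.
\end{lem}

\begin{proof}
Write $X=(X_L,Z)$, with $X_L$ tangent to $L$ and with
$Z=d\pi_0(X)=|Z|e^{i\phi}$. Choose a locally bounded function
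$A:[0,\infty)\to\frac\pi2+\pi\Z$ such that
$A(s)\ge2+\max_\ell|\phi(\ell,s,0)|$.

Let $\delta:\R\to(0,\frac13]$ be smooth. The estimates below require that
$\delta$, $|\delta'|$ and $|\delta''|$ be small on each bounded interval, with
bounds that depend only on $X$, $A$ and the interval. Lemma~\ref{lem-slow}
provides such a $\delta$.

Define a diffeomorphism $\sigma$ of $\R$ by $\sigma'=\delta\circ\sigma$ and
$\sigma(0)=0$. Introduce coordinates $(\ell,a+ib)\in L\times\C$ on $W$ by
$s=\sigma(a)$ and $x=\delta(s)b$. In these coordinates,
$$\delta X=\big(\,\delta X_L\,,\ Z-i\delta'(s)\,b\,\mathrm{Re}\,Z\,\big).$$
For $k\ge1$, let
$$A_k:=A(\sigma(k\pi)),\quad \phi_k(\ell):=\phi(\ell,\sigma(k\pi),0),\quad
T_k(\ell):=A_k+(-1)^k\phi_k(\ell).$$
For each $\ell$, Lemma~\ref{lem-scroll} gives a curve $\Gamma(\ell,a)$ with
tangent angle $\alpha(\ell,a)$. Let $P'$ be the hypersurface parametrized by
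$(\ell,a)\mapsto(\ell,\Gamma(\ell,a))$, for $a\ge\pi$. Let $c:=\sigma(\pi)$.
Some $f\in\scrg$ takes the point $(\ell,a+i0)$ to $(\ell,\Gamma(\ell,a))$, for
all $a\ge\pi$: use a cut-off shear in $b$, followed by $\Theta$. We show that
$g:=f^{-1}$ works.

Fix $k\ge1$, and restrict to $a\in[k\pi,(k+1)\pi]$. Below, ``bounded'' refers
to bounds that are independent of $\delta$, and that are uniform as long as
$\sigma(k\pi)$ stays in a bounded interval. The first two derivatives of
$\Gamma$ are bounded, and $|\partial_a\Gamma|$ is bounded away from zero.
Along $P'$, let
$$\widehat Z:=Z-i\delta'(s)\,b\,\mathrm{Re}\,Z-\delta\cdot d_\ell\Gamma(X_L).$$
As a function of $(\ell,a)$, this is as $C^1$ close as we wish to
$Z(\ell,\sigma(k\pi),0)$. So it has an argument $\widehat\phi$ that is $C^1$
close to $\phi_k$, and is within $\frac12$ of both $\phi_k$ and $\phi_{k+1}$.
Let $\Delta:=\alpha-\widehat\phi$. The component of $X$ normal to $P'$ is a
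nowhere zero multiple of $\sin\Delta$.

At the two ends of our interval, $\alpha$ has the values $(-1)^kA_k+\phi_k$
and $(-1)^{k+1}A_{k+1}+\phi_{k+1}$. So, wherever $\Delta\in\pi\Z$, the value of
$\alpha$ differs from both end values by more than $1$. At such points,
Lemma~\ref{lem-scroll}(iii) and compactness show that
$(-1)^k\partial_a\alpha$ is negative and bounded away from zero. The same then
holds for $(-1)^k\partial_a\Delta$. It follows that, for each $\ell$, the
function $\Delta$ attains every multiple of $\pi$ between $(-1)^kA_k$ and
$(-1)^{k+1}A_{k+1}$ exactly once, and attains no other multiple of $\pi$. So
the tangencies form a nonempty finite family of disjoint smooth graphs over
$L$.

At a tangency, $\delta X$ has components $(\delta X_L,v)$ in the parameters
$(\ell,a)$, where $|v|=|\widehat Z|/|\partial_a\Gamma|$ is bounded away from
zero. Since $d_\ell\Delta$ is bounded and $\delta$ is small, the derivative of
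$\Delta$ along $X$ is nonzero there. This is the second condition in the
definition of folded.
\end{proof}

\begin{lem}\label{lem-planar}
Let $X$ be a nowhere zero vector field on $W$. Then there exist $g\in\scrg$,
and a vector field $Y$ and a smooth function $u$ on the planar half strip
$\{s\ge1,\ |x|\le1\}$, such that
\begin{itemize}
\item[(i)] $g_*X\sim(0,Y)$ on $H(1)$,
\item[(ii)] $Yu=1$, \quad and
\item[(iii)] $Ys=0$ wherever the distance from $s$ to $\Z$ exceeds $\frac14$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemmas~\ref{lem-arg} and~\ref{lem-folded}, we may assume that $X$ is folded
beyond some $c$. After applying an element of $\scrg$ that changes only the
coordinate $s$, we may assume that the tangencies on $P\cap\{s\ge0\}$ are the
sets $\Phi_j:=P\cap\{s=j\}$, for $j=1,2,\ldots$. Along $\Phi_j$ we have
$X(Xx)=(Xs)\,\partial_s(Xx)$, so both factors are nonzero.

Choose a smooth function $q(s)$, whose zeros are simple and are exactly the
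positive integers, that has the sign of $Xx$ on $P\cap\{s\ge0\}$. Choose a
smooth $p(s)$, supported in $\bigcup_{j\ge1}[j-\frac14,j+\frac14]$, such that
$p(j)$ has the sign of $Xs$ on $\Phi_j$. Let $Y_0:=p\,\partial_s+q\,\partial_x$.
We will only use $X$ near $P\cap\{s\ge1\}$. So we may alter $X$ on
$\{s\le\frac12\}$, and assume that it is transverse to $P$ on $\{s<1\}$ and
equals $Y_0$ near $P\cap\{s\le\frac14\}$.

{\it Claim:} Some element of $\scrg$ preserves $P$, fixes each $\Phi_j$, and
carries $Y_0$ to a positive multiple of $X$ near $P$.

{\it Proof of claim:} Near $\Phi_j$, the set $\Sigma:=\{Xx=0\}$ is a
hypersurface transverse to both $X$ and $P$. So $\ell$ and $w:=x$ are
coordinates on $\Sigma$. Extend them so as to be constant along the orbits of
$X$, and let $t$ be the flow time from $\Sigma$. Then $x=w+t^2e$, where $e$ is
smooth and has the sign of $X(Xx)$. Let $z:=t\sqrt{|e|}$. In the coordinates
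$(\ell,w,z)$, we have
$$x=w\pm z^2,\qquad X\sim\partial_z,\qquad\Phi_j=\{w=z=0\}.$$
The same construction applies to $Y_0$, with the same sign. Matching the two
systems of coordinates gives a diffeomorphism $F_j$ between neighborhoods of
$\Phi_j$. It preserves the function $x$, fixes $\Phi_j$ pointwise, and
preserves the sides of $\Phi_j$ in $P$. Rescale $X$ so that $(F_j)_*Y_0=X$ near
$\Phi_j$, for all $j$.

By Lemma~\ref{lem-collar}, some diffeomorphism $f$ of $P$ agrees with $F_j$
near $\Phi_j$, for all $j$, and is isotopic to the identity with support near
$\bigcup\Phi_j$. Off $\bigcup\Phi_j$, both $X$ and $Y_0$ are transverse to $P$.
There, for $y\in P$ and small $t$, let $F$ take the time $t$ image of $y$ under
$Y_0$ to the time $t$ image of $f(y)$ under $X$. At points of $P$ near
$\Phi_j$, the germ of $F$ agrees with that of $F_j$. We thus get a
diffeomorphism $F$ between neighborhoods of $P$, with $F_*Y_0=X$. It extends
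$f$, preserves the sides of $P$, and is the identity near
$P\cap\{s<\frac14\}$.

Use the isotopy to extend $f$ to an element $\widehat f\in\scrg$ that preserves
$x$. Now apply Lemma~\ref{lem-collar} to $\widehat f^{-1}\circ F$.
{\it End of proof of claim.}

So we may assume that $X\sim Y_0$ on $\{s\ge1,\ |x|\le\nu(s)\}$, for some
smooth $\nu:\R\to(0,1]$. Let $u_0:=\int_0^sp+q(s)x$. Then
$Y_0u_0=p^2+q^2+pq'x$, and this is positive on the same region, once $\nu$ is
small enough. The map $(\ell,s,x)\mapsto(\ell,s,x/\nu(s))$ takes that region to
$H(1)$, and extends from the region to an element of $\scrg$. Let $Y$ and $u$
be the images of $Y_0/(Y_0u_0)$ and $u_0$.
\end{proof}

\section{Results about round handles}

The next lemma is the main step. The old orbits that pass near the attaching
region are made to spin around its circle factor, faster and faster as they get
closer. Outside that region they unwind again. Since this is done by a
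diffeomorphism, they all remain closed.

\begin{lem}\label{lem-glue}
Let $N$ be a compact $n$-manifold and let $X$ be a circular vector field on
$\Int N$. Let $K\subseteq\Int N$ be compact. Let $N'$ be obtained from $N$ by
attaching a round $k$-handle $R$, where $1\le k\le n-2$. Then there exist a
diffeomorphism $e$ of $\Int N$ and a circular vector field $X'$ on $\Int N'$
such that
\begin{itemize}
\item[(i)] $X'\sim e_*X$ on $\Int N$, \quad and
\item[(ii)] near $K$, the map $e$ is the identity and $X'=X$.
\end{itemize}
\end{lem}

\begin{proof}
Let $m:=n-2-k$. Extend the attaching map to an embedding of
$S^1\times S^{k-1}\times\R^{m+1}$. Embed $S^m\times\R$ in $\R^{m+1}$ so that the
image of $S^m\times(-1,1)$ contains $D^{m+1}$. With
$L:=S^1\times S^{k-1}\times S^m$, we get an embedding of $L\times\R$ in
$\partial N$, compatible with $\partial_\theta$, such that $L\times(-1,1)$
contains the attaching region. If $L$ is disconnected, what follows is done
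separately for each component.

Choose a collar $\partial N\times[0,\infty)$ that misses a neighborhood of $K$,
with collar coordinate $y=e^{-s}$. This identifies $W$ with an open subset of
$\Int N$. Each element of $\scrg$ extends by the identity to $\Int N$. We glue
$R$ to $N$ using this collar and a collar of $R$ invariant under
$\partial_\theta$.

Take $g$, $Y$ and $u$ from Lemma~\ref{lem-planar}. Take $\eps(s)$ from
Lemma~\ref{lem-slow}, for a function $\mu$ to be chosen below. By
Lemma~\ref{lem-planar}(iii), we have $Y\eps=0$, so $Y(u/\eps)=1/\eps$. Extend
$u/\eps$ to a smooth function $v(s,x)$ on $\R^2$ that vanishes outside
$\{s\ge0,\ |x|\le2\}$. Let $g'\in\scrg$ be the map that adds $v(s,x)$ to
$\theta$, and let $e:=g'\circ g$. On $H(1)$, we get
$$e_*X\quad\sim\quad\eps^{-1}\partial_\theta+Y\quad\sim\quad
\partial_\theta+\eps Y.$$

Write $\eps Y$ in the coordinates $(y,x)$. Each partial derivative of each
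coefficient is a finite sum of terms $\eps^{(i)}(s)f(s,x)$, where $f$ is
continuous on the half strip and does not depend on $\eps$. Only countably many
functions $f$ occur. So we can choose $\mu$ such that, for each of them,
$\mu(s)\max_{|x|\le1}|f(s,x)|\to0$ as $s\to\infty$. Then $\eps Y$ extends
smoothly to $y=0$, and vanishes there to all orders.

On $\Int N$, let $X'$ be a positive multiple of $e_*X$ that equals
$\partial_\theta+\eps Y$ on $H(1)$ and equals $X$ near $K$. The rest of
$\Int N'$ consists of $\Int R$ and the interior of the attaching region. It is
a union of circles tangent to $\partial_\theta$, and there we let
$X':=\partial_\theta$. Then $X'$ is $C^\infty$ and circular.
\end{proof}

The following is a case of Asimov's fundamental lemma \cite{As75}.

\begin{lem}\label{lem-round}
Let $n\ge3$ and $1\le k\le n-1$. Let $Q$ be obtained from a compact
$n$-manifold $N$ by attaching an ordinary $k$-handle.
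\begin{itemize}
\item[(i)] If $k=1$, then $Q$ with a suitable trivial $2$-handle added is
diffeomorphic to $N$ with a round $1$-handle attached.
\item[(ii)] If $k\ge2$, then $Q$ with a suitable trivial $(k-1)$-handle added is
diffeomorphic to $N$ with a round $(k-1)$-handle attached.
\end{itemize}
The diffeomorphism may be taken to be the identity on any given compact subset
of $\Int N$.
\end{lem}

\begin{proof}
{\it Proof of (i):} Let $T$ be a standard copy of $S^1\times D^{n-2}$ in
$\Int D^{n-1}$. Then $D^1\times T$ is a round $1$-handle inside the given
handle $D^1\times D^{n-1}$. Now $T$ is a ball together with a neighborhood of
an arc parallel to the boundary of that ball. So $D^1\times T$ is a thinner
copy of the given handle, together with a neighborhood of a boundary parallel
$2$-disc. That neighborhood is a trivial $2$-handle.
{\it End of proof of (i).}

{\it Proof of (ii):} Work in $Q$ with an exterior collar added. Let $C$ be the
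central $k$-disc of the handle. Near a point of $\partial C$, choose coordinates
$$(t,a,a',b,b')\in\R\times\R\times\R^{k-2}\times\R\times\R^{n-k-1}$$
in which $N=\{t\le0\}$ and $C=\{t\ge0,\ b=0,\ b'=0\}$. Let
$$E:=\{a=0,\ \ b'=0,\ \ t^2+|a'|^2+b^2=1,\ \ t\ge0,\ \ b\ge-\tfrac12\}.$$
This is a $(k-1)$-ball, and $E\cap N$ is a $(k-2)$-ball in its boundary. So the
union $N_1$ of $N$ with a thin neighborhood of $E$ is isotopic to $N$.

The set $E\cap C$ is an unknotted, properly embedded $(k-2)$-disc in $C$. Hence
$C\backslash\Int N_1\cong S^1\times D^{k-1}$. Since $C$ has trivial normal
bundle, the union $N_2$ of $N_1$ with a much thinner neighborhood of $C$ is
$N_1$ with a round $(k-1)$-handle attached.

On the other hand, $N_2$ is a regular neighborhood of $N\cup C\cup E$. The part
$E\cap\{b\le0\}$ collapses into $N\cup C$. The part $E\cap\{b\ge0\}$ is a
$(k-1)$-disc with boundary in $N\cup C$, and it is parallel into $N\cup C$
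across a quarter ball. So $N_2$ is $Q$ with a trivial $(k-1)$-handle added.
{\it End of proof of (ii).}

All these isotopies can be kept away from a given compact subset of $\Int N$.
\end{proof}

\section{The iteration}

\begin{lem}\label{lem-iterate}
Let $M$ be an open manifold of dimension $n\ge4$. Let $N$ be a core in $M$, and
let $X$ be a circular vector field on $\Int N$. Let $K\subseteq\Int N$ and
$C\subseteq M$ be compact. Then there exist a core $N'$, a circular vector field
$X'$ on $\Int N'$, and an embedding $e:\Int N\to\Int N'$, such that
\begin{itemize}
\item[(i)] $N\cup C\subseteq\Int N'$,
\item[(ii)] $e$ maps each orbit of $X$ onto an orbit of $X'$, \quad and
\item[(iii)] near $K$, the map $e$ is the identity and $X'=X$.
\end{itemize}
\end{lem}

\begin{proof}
Choose a core $Q$ with $N\cup C\subseteq\Int Q$. Each component of
$Q\backslash\Int N$ meets $\partial N$, because $Q$ is connected. It also meets
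$\partial Q$, because $N$ is a core. By the usual cancellation of $0$-handles
and $n$-handles (\cite[\S8]{M65}), $Q$ is obtained from $N$, up to collars, by
attaching finitely many handles of indices between $1$ and $n-1$.

Apply Lemma~\ref{lem-round} to these handles in turn. A trivial handle is added
along a small disc in the boundary, and that disc can be moved off the
attaching region of the next handle. We conclude that attaching finitely many
round handles to $N$, of indices between $1$ and $n-2$, gives a manifold
diffeomorphic to $Q$ with some trivial handles added. The diffeomorphism is the
identity near $K$.

Realize these trivial handles in $M$, inside small disjoint balls centered on
$\partial Q$, and let $N'\subseteq M$ be the result. Their indices are at most
$n-2$; for the trivial $2$-handles of Lemma~\ref{lem-round}(i), this uses
$n\ge4$. So they are neighborhoods of discs of codimension at least two, and
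they do not disconnect any component of $M\backslash Q$. Thus $N'$ is a core.

Now apply Lemma~\ref{lem-glue} once for each round handle, and transport the
result to $N'$.
\end{proof}

\section{Results about invariant sets in dimension three}

In this section, $M$ is an oriented open $3$-manifold, with a fixed circular
vector field $X$. The least period of an orbit $\gamma$ is $\per(\gamma)$. Let
$h_\gamma$ be the first return map of a small disc transverse to $\gamma$, and
let $A_\gamma$ be its derivative at $\gamma$. Since $\det A_\gamma>0$, all the
eigenvalues of $A_\gamma$ that are roots of unity have the same order. When
there are such eigenvalues, we call that order $o(\gamma)$.

Let $B$ be a closed invariant set. An orbit $\gamma\subseteq B$ is
{\bf regular in $B$} if $h_\gamma$ fixes every point of $B$ near $\gamma$. In
that case, $\gamma$ has a neighborhood in $B$ of the form $D\times S^1$. Here
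$D$ is the intersection of $B$ with a small closed transverse disc, and the
sets $\{d\}\times S^1$ are orbits.

\begin{lem}\label{lem-regular}
The orbits that are regular in $B$ have dense union in $B$.
\end{lem}

\begin{proof}
If points of periods $t_i$ converge to a point of $\gamma$, and
$t_i\to t<\infty$, then $t$ is a positive integer multiple of $\per(\gamma)$.
So the sets $\{\per\le t\}$ are closed. By the Baire Category Theorem, each
nonempty open subset of $B$ contains a nonempty open subset on which $\per$ is
bounded. Choose a point there whose period is more than half the supremum.
Then $\per|B$ is continuous at that point, so its orbit is regular.
\end{proof}

The next observation is familiar from the theory of virtual periods of Chow,
Mallet-Paret and Yorke.

\begin{lem}\label{lem-order}
Suppose that the fixed point of $h:=h_\gamma$ on $\gamma$ is a limit of other
points $x_i$, all of least period $r$ under $h$. Then $r=o(\gamma)$.
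\end{lem}

\begin{proof}
Put the fixed point at $0\in\R^2$. If $r=1$, then $A_\gamma$ fixes any
subsequential limit of $x_i/|x_i|$. Suppose $r>1$, and let $d<r$ divide $r$.
We have
$$\sum_{j=0}^{r/d-1}\left[h^{jd}(h^dx_i)-h^{jd}(x_i)\right]=0.$$
Divide by $|h^dx_i-x_i|$ and pass to a limit. We find that
$\sum_jA_\gamma^{jd}$ is singular, so $A_\gamma$ has an eigenvalue $\lambda$
with $\lambda^r=1\ne\lambda^d$. Thus $o(\gamma)$ divides $r$, and divides no
proper divisor of $r$.
\end{proof}

Let $K$ be a compact invariant set. A \v Cech class $\omega\in\check H^1(K;\Q)$
is {\bf positive} if $\omega(\gamma)>0$ for every orbit $\gamma\subseteq K$.
Any class extends to a compact manifold neighborhood of $K$. So, after
multiplying by a positive integer, we may assume that its values on orbits are
integers. For such an $\omega$, and for each integer $m\ge1$, let $K(m)$ be the
set of points each of whose neighborhoods meets infinitely many orbits
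$\gamma\subseteq K$ with $\omega(\gamma)=m$. The set $K(m)$ is closed and
invariant.

\begin{lem}\label{lem-positive}
Let $\omega$ be a positive class on $K$, with integer values.
\begin{itemize}
\item[(i)] For some $c>0$, every orbit $\gamma$ contained in a small enough
neighborhood of $K$ satisfies $\omega(\gamma)\ge c\cdot\per(\gamma)$.
\item[(ii)] If $\gamma\subseteq K(m)$, then $m=o(\gamma)\,\omega(\gamma)$.
In particular, the sets $K(m)$ are pairwise disjoint.
\item[(iii)] Each component of $K$ is a single orbit or lies in one $K(m)$.
\end{itemize}
\end{lem}

\begin{proof}
Represent $\omega$ by a closed $1$-form near $K$. If (i) fails, then a limit of
probability measures on orbits is an invariant probability measure on $K$ for
which $\omega(X)$ has nonpositive integral. However, the time average of
$\omega(X)$ is positive at every point of $K$. This contradicts the Birkhoff
Ergodic Theorem.

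By (i), the orbits in $K$ with value $m$ have bounded periods. So those that
come close to $\gamma$ correspond to periodic points of $h_\gamma$, of least
period $m/\omega(\gamma)$. Now (ii) follows from Lemma~\ref{lem-order}.

An orbit of value $m$ outside $K(m)$ is isolated among the orbits of value $m$.
So only countably many orbits of $K$ lie outside $\bigcup K(m)$. Now (iii)
follows from (ii) and Lemma~\ref{lem-pointset}(i).
\end{proof}

\begin{lem}\label{lem-exists-positive}
Every nowhere dense compact invariant set has a positive class.
\end{lem}

\begin{proof}
Suppose not. By Lemma~\ref{lem-positive}(i), the intersection of a chain of
counterexamples is a counterexample. So there is a minimal counterexample $K$.
By Lemma~\ref{lem-regular}, some orbit has a neighborhood $D\times S^1$ in $K$.
Choose a nonempty, invariant, relatively open $Z\subseteq K$ whose closure
$K_0=D_0\times S^1$ lies in the relative interior of $D\times S^1$. Let
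$$K_1:=K\backslash Z,\qquad\qquad I:=K_0\cap K_1=D_1\times S^1.$$

By minimality, $K_1$ has a positive class $\omega_1$ with integer values. Its
value on orbits is locally constant on $K_1\cap(D\times S^1)$. So $I$ is the
disjoint union of finitely many compact sets $I_m$, where the value on $I_m$ is
$m$. If a component of $K_1$ meets $I_m$ and is not a single orbit, then it
meets $K_1(m)$. By Lemma~\ref{lem-positive}(ii,iii), no component of $K_1$
meets two of the sets $I_m$. By Lemma~\ref{lem-pointset}(ii), we can partition
$K_1$ into finitely many compact sets, each meeting at most one $I_m$.
Rescaling $\omega_1$ on each of them, we may assume that $\omega_1$ has value
$1$ on every orbit in $I$.

By the K\"unneth formula, $\omega_1|I$ is the sum of the generator of
$H^1(S^1)$ and a class $\beta\in\check H^1(D_1;\Q)$. As $D_0$ is compact and
nowhere dense in the plane, it has dimension at most one. So $\beta$ extends to
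$D_0$. Thus $\omega_1|I$ extends to a class on $K_0$ with value $1$ on every
orbit. The Mayer--Vietoris sequence now gives a positive class on $K$, a
contradiction.
\end{proof}

Assume, for the rest of this section, that $b_2(M)<\infty$. Let $\scru$ be the
set of all dense, open, invariant subsets $U\subseteq M$ such that
\begin{itemize}
\item[(a)] $H_2(U)\to H_2(M)$ is injective, \quad and
\item[(b)] every component $V$ of $U$ satisfies $b_1(V)\le1+b_2(V)$.
\end{itemize}
Since $H_3(M)=0$, the kernel in (a) is $H_3(M,U)$. By duality, this is
$\check H^0_c(M\backslash U;\Q)$. So, by Lemma~\ref{lem-pointset}(ii),
condition (a) holds if and only if $M\backslash U$ has no compact component.

\begin{lem}\label{lem-enlarge}
Let $U\in\scru$, and assume that $U\ne M$. Then $U$ is properly contained in
some $U'\in\scru$.
\end{lem}

\begin{proof}
Let $B:=M\backslash U$. By Lemma~\ref{lem-regular}, some orbit has a
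neighborhood $D\times S^1$ in $B$. Choose a nonempty, invariant, relatively
open $Z\subseteq B$ with $\overline Z\subseteq D\times S^1$. Let $\scry$ be the
set of all compact, relatively open subsets of $B\backslash Z$. It is closed
under finite unions. Each $Y\in\scry$ is invariant, and $Z\cup Y$ is open in
$B$. Let
$$U_Y:=U\cup Z\cup Y,\qquad\qquad U':=\bigcup_{Y\in\scry}U_Y.$$
Then $U'$ is open and invariant. Its complement is the union of the noncompact
components of $B\backslash Z$, so $U'$ satisfies (a). It remains to prove (b).

Call an orbit $\gamma\subseteq B\cap U'$ {\bf plain} if it is regular in $B$
and $o(\gamma)=1$.

{\it Claim 1:} The orbits in $B\cap U'$ that are not plain form a locally finite
family in $U'$. Also, for each $Y\in\scry$, some cohomology class on a
neighborhood of $\overline Z\cup Y$ has value $1$ on each plain orbit in
$Z\cup Y$.

{\it Proof of Claim 1:} Fix $Y\in\scry$, and let $K:=\overline Z\cup Y$. By
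Lemma~\ref{lem-exists-positive}, $K$ has a positive class $\omega$ with integer
values. Its value on orbits is locally constant on $\overline Z$, so it takes
finitely many values there.

Let $C$ be a component of $K$ that meets $Z\cup Y$. Since $B$ has no compact
component, and $Z\cup Y$ is open in $B$, Lemma~\ref{lem-pointset}(ii) shows
that $C\not\subseteq Z\cup Y$. So $C$ properly contains an orbit
$\gamma_0\subseteq\overline Z\backslash(Z\cup Y)$. Near $\gamma_0$, the set $K$
coincides with $\overline Z$. Thus $\gamma_0\subseteq K(m)$, where
$m:=\omega(\gamma_0)$, and then $C\subseteq K(m)$. As $Z\cup Y$ is dense in
$K$, we see that $K$ is the disjoint union of finitely many of the sets $K(m)$.
By Lemma~\ref{lem-positive}(i,ii), the periods on $K$ are bounded.

Let $\gamma$ be an orbit in $Z\cup Y$. It is not isolated in $B$. By the bound
on periods and Lemma~\ref{lem-order}, the map $h_\gamma^{o(\gamma)}$ fixes all
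points of $B$ near $\gamma$, and those off $\gamma$ have least period
$o(\gamma)$ under $h_\gamma$. So all the other orbits of $B$ near $\gamma$ are
regular. They are not isolated, so they are plain, again by
Lemma~\ref{lem-order}. This proves the first assertion. For the second, divide
$\omega$ by $m$ near $K(m)$, and use Lemma~\ref{lem-positive}(ii).
{\it End of proof of Claim 1.}

Let $\gamma$ be plain. The eigenvalues of $A_\gamma$ are $1$ and
$\det A_\gamma>0$. So the maps $h_t:=(1-t)h_\gamma+t\cdot\mathrm{id}$, for
$0\le t\le1$, are all injective on some transverse disc, and they fix every
point of $B$ in that disc. For $p$ in a smaller disc $\Delta$, let $c_p$ be the
loop that follows the flow from $p$ to $h_\gamma(p)$, and then returns along
$t\mapsto h_t(p)$. If $p\in U$, then $c_p$ lies in $U$. If $p\in B$, then $c_p$
runs once around the orbit of $p$. We take $\Delta$ so small that all these
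loops lie in $U'$ and all these orbits are plain.

By a {\bf crossing}, we mean a path $e$ in such a disc $\Delta$, with both
endpoints in $U$. It defines a class $[e]\in H_1(U',U)$. The loops $c_p$, for
$p$ on $e$, sweep out an annulus, which defines a class
$\langle e\rangle\in H_2(U',U)$.

{\it Claim 2:} If $\sum r_e\langle e\rangle=0$, for finitely many crossings $e$
and $r_e\in\Q$, then $\sum r_e[e]=0$.

{\it Proof of Claim 2:} The given relation holds in $H_2(U_Y,U)$, for some
$Y\in\scry$. Let $\omega$ be the class from Claim~1, defined on an open set $O$
with $Z\cup Y\subseteq O\subseteq U_Y$. By excision,
$H_*(U_Y,U)=H_*(O,O\cap U)$. So cap product with $\omega$ gives a linear map
$H_2(U_Y,U)\to H_1(U_Y,U)$.

Since $U$ is dense, we can perturb each $e$ in its disc and subdivide it into
very short crossings. Those that miss $B$ contribute zero to both
$\langle e\rangle$ and $[e]$. For each of the others, the annulus lies in $O$,
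and $\omega$ has value $1$ on its loops. So, up to one overall sign, cap
product takes $\langle e\rangle$ to $[e]$. {\it End of proof of Claim 2.}

Let $V'$ be a component of $U'$, and let $V:=V'\cap U$. Consider the exact
sequence
$$H_2(V)\to H_2(V')\to H_2(V',V)\xrightarrow{\partial}H_1(V)\to H_1(V')\to
H_1(V',V).$$
The first map is injective, by (a). Let $S\subseteq H_1(V')$ be a finite
dimensional subspace. We must show that $\dim S\le1+b_2(V')$.

Let $S_0$ be the intersection of $S$ with the image of $H_1(V)$. It is carried
by finitely many components of $V$. Fix a base point in $V$. Choose paths from
it to each of those components, and finitely many based loops whose classes
span a subspace containing $S$. By Claim~1 and general position, we may assume
that these paths and loops meet $B$ only in plain orbits. After subdividing
them and sliding along the flow, we may assume that each is a concatenation of
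paths in $V$ and crossings.

Let $E$ and $F$ be the spans of the classes $[e]$ and $\langle e\rangle$ of
these crossings. By Claim~2, we have $\dim E\le\dim F$. Let $V_1,\ldots,V_m$ be
the components of $V$ that contain the base point or an endpoint of one of the
crossings. The graph with these components as vertices and the crossings as
edges is connected. So the boundary map $E\to H_0(V)$ has rank $m-1$. Its
kernel contains the image of $S$ in $H_1(V',V)$. Therefore
$$\dim(S/S_0)\quad\le\quad\dim F-m+1.$$
Next, $S_0$ lies in the image of $\bigoplus_iH_1(V_i)$. This sum contains
$\partial F$, which maps to zero in $H_1(V')$. By exactness,
$\dim\partial F\ge\dim F-b_2(V')+b_2(V)$. By (b) for $U$, we have
$\sum_ib_1(V_i)\le m+b_2(V)$. Therefore
$$\dim S_0\quad\le\quad m-\dim F+b_2(V').$$
Adding the two inequalities gives $\dim S\le1+b_2(V')$.
\end{proof}

\section{The foliations and the counterexamples}

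\begin{thm}\label{thm-yes}
Let $M$ be a connected noncompact manifold of dimension $n\ge4$. Then $M$ has a
nowhere zero $C^\infty$ vector field all of whose orbits are periodic. In
particular, $M$ has a $C^\infty$ foliation by circles.
\end{thm}

\begin{proof}
Let $C_0\subseteq C_1\subseteq\cdots$ be compact sets with union $M$. Let $N_0$
be a standard copy of $S^1\times D^{n-1}$ in a chart, and let
$X_0:=\partial_\theta$. Then $N_0$ is a core, and $X_0$ is circular.

Suppose that, for all $i\le j$, we have cores $N_i$, circular vector fields
$X_i$ on $\Int N_i$, and embeddings $e_{ij}:\Int N_i\to\Int N_j$, with $e_{jj}$
the identity. Suppose also that we have fixed compact sets
$C_{i0}\subseteq C_{i1}\subseteq\cdots$ in $\Int N_i$ whose interiors cover
$\Int N_i$. Choose a compact set $K_j\subseteq\Int N_j$ that contains
\begin{itemize}
\item $N_{j-1}$, \ if $j\ge1$, \qquad and
\item $e_{ij}(C_{ij})$, \ for all $i\le j$.
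\end{itemize}
Apply Lemma~\ref{lem-iterate} to $N_j$, $X_j$, $K_j$ and $C_j$, obtaining
$N_{j+1}$, $X_{j+1}$ and $e$. Let $e_{i,j+1}:=e\circ e_{ij}$.

The sets $K_j$ increase, and their interiors cover $M$. Also, $X_{j+1}=X_j$ on
$K_j$. So there is a nowhere zero $C^\infty$ vector field $X_\infty$ on $M$
that equals $X_j$ on $K_j$, for every $j$.

Fix $p\in M$, and choose $i$ such that $p\in K_i$. Let $\gamma$ be the orbit of
$p$ under $X_i$. It is compact, so $\gamma\subseteq C_{ij}$, for some $j\ge i$.
Then $e_{ij}(\gamma)$ is a periodic orbit of $X_j$ contained in $K_j$. So it is
a periodic orbit of $X_\infty$, and it passes through $e_{ij}(p)=p$.
\end{proof}

\begin{cor}
Every closed connected manifold of dimension at least four has a $C^\infty$
flow with exactly one fixed point, all of whose other orbits are periodic.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm-yes} to the complement of a point. Multiply the vector
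field by a positive function that decays fast enough, with all its derivatives,
at that point.
\end{proof}

\begin{thm}\label{thm-no}
Let $M$ be a connected, noncompact, orientable $3$-manifold. Assume that $M$
has a nowhere zero $C^\infty$ vector field all of whose orbits are periodic.
Then $b_1(M)\le1+b_2(M)$.
\end{thm}

\begin{proof}
We may assume that $b_2(M)<\infty$. Take a maximal family of pairwise disjoint
invariant open solid tori. By Lemma~\ref{lem-regular} with $B=M$, their union
is dense. This union belongs to $\scru$, so $\scru\ne\emptyset$.

Let $U$ be the union of a chain in $\scru$. Homology commutes with directed
unions of open sets, so $U$ satisfies (a). A component $V$ of $U$ is a directed
union of components $V_i$ of members of the chain. By (a), each map
$H_2(V_i)\to H_2(V)$ is injective. Any finite dimensional subspace of $H_1(V)$
lies in the image of some $H_1(V_i)$, and so has dimension at most
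$1+b_2(V_i)\le1+b_2(V)$. Thus $U\in\scru$.

By Zorn's Lemma, $\scru$ has a maximal element. By Lemma~\ref{lem-enlarge},
that element is $M$.
\end{proof}

The inequality is sharp for every value of $b_1\ge1$. Indeed, by
Lemmas~\ref{lem-glue} and~\ref{lem-round}(i), an open orientable handlebody of
genus $g\ge1$, with $g-1$ points removed, has a circular vector field. By
Theorem~\ref{thm-no}, removing fewer points does not suffice.

\begin{cor}
Let $N$ be a compact connected $3$-manifold with $\chi(N)<0$. Then $\Int N$ has
no $C^\infty$ foliation by circles. Consequently, for $n\ge3$, all open
$n$-manifolds have $C^\infty$ foliations by circles if and only if $n\ge4$.
\end{cor}

\begin{proof}
Suppose that $\Int N$ has such a foliation. Pass to a finite connected cover on
which both the manifold and the foliation are orientable. This cover has a
circular vector field, and its Euler characteristic $1-b_1+b_2$ is negative.
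That contradicts Theorem~\ref{thm-no}. For the last assertion, let $N$ be a
handlebody of genus two, and use Theorem~\ref{thm-yes}.
\end{proof}

\end{document}
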